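\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\N}{\mathcal{H}}
\newcommand{\M}{\mathscr{M}_{\mathcal{H}}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\rep}[1]{\mathbf{#1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fl}{Fl}

\newtheorem{thm}{Theorem}[section]
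\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{redlem}[thm]{Reduction Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Unirationality of $\M$ up to multiplicity six]
{Unirationality of the moduli spaces of curves with Weierstrass
semigroups of multiplicity at most six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14H10, 14H55; Secondary 14H60, 14M20}
\keywords{Moduli spaces, Weierstrass gaps, sextic covers, principal bundles}

\begin{abstract}
We prove that every irreducible component of the moduli space of smooth
pointed complex curves with a given Weierstrass semigroup of multiplicity at
most six is unirational. There is no restriction on the genus or on the gap
sequence. The curves are constructed from icosahedrally equivariant
$E_8$-bundles.
\end{abstract}

\maketitle

\section{Introduction}

Let $\N$ be a numerical semigroup of genus $g>0$, and let
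$\M\subseteq\mathscr M_{g,1}$ be the locus of the smooth pointed complex curves
whose Weierstrass semigroup is $\N$. Two kinds of information about $\M$ concern
us here. The first consists of estimates for its dimension. There are the
lower bounds of Eisenbud and Harris \cite{EH87} and of Pflueger \cite{Pf18}, the
upper bound of Deligne \cite{De73}, and, for symmetric semigroups, the upper
bounds of Contiero and St\"ohr \cite{CS13}.

The second is more precise: for certain semigroups the general curve of $\M$ can
be written down with free parameters. This has been done in many cases of small
genus (see \cite{Bu11,St22}). In arbitrary genus it rests on structure theorems.
If $\N$ has at most three generators, or is symmetric with four generators, then
the monomial curve of $\N$ is unobstructed, and Pinkham's theory \cite{Pi74}
exhibits $\M$ as an open subset of a weighted projective space. If the
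multiplicity of $\N$, that is, its smallest positive element, is at most five,
then one has the structure theorems for covers of degree at most five
\cite{CE96,Ca96}.

These tools give out in multiplicity six. Already for the semigroups
$$\langle 6,\,2+6\tau,\,3+6\tau,\,4+6\tau,\,5+6\tau\rangle$$
the equations of the moduli space are so involved that Contiero and St\"ohr
work with their quadratic parts. The dimension has been found for some
symmetric families of this kind \cite{CFV18}. For sextic covers of the line,
Frengley and Vemulapalli \cite{FV26} have determined which splitting types of
the direct image of the structure sheaf occur, and Gei\ss{} \cite{Ge12} has
parametrized the general cover in finitely many genera.

In this paper we prove that \emph{for every numerical semigroup $\N$ of
multiplicity at most six, every irreducible component of $\M$ is unirational}.
More precisely, $\M$ is the union of the images of finitely many rational
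varieties (cf.\ Theorem \ref{main}). No genericity is assumed, so the theorem
includes the components of excess dimension and those along which the
deformation theory is obstructed. Some condition on $\N$ is necessary, since
$\mathscr M_{g,1}$ is not unirational for large odd $g$ \cite{HM82}. We make no
claim about multiplicity seven, and we do not obtain a closed formula for
$\dim\M$.

In Section \ref{construction} we construct a substitute for the missing
structure theorem. Quintic algebras are parametrized by a graded piece of the
Lie algebra $E_8$ (see \cite{WY92}). For sextic algebras we use the subgroup
$\Alt_5\times\Sym_6$ of $E_8$ discovered by Borovik \cite{Bo89}. We show that a
component of the stack of $\Alt_5$-equivariant $E_8$-bundles on the projective
line carries an algebra of rank six, from which every smooth sextic cover is
pulled back (cf.\ Corollary \ref{lift}). The key bundle is modelled on the
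minimally unstable bundles of Friedman and Morgan \cite{FM00}.

A pointed curve thus becomes an $E_8$-bundle on a product of two orbifold lines,
and its Weierstrass semigroup is read off from the splitting type along one
fibre. In Section \ref{method} we parametrize these bundles while keeping that
splitting type fixed, however unbalanced it may be (cf.\ Theorem \ref{global}).
To do so we carry Harder's proof \cite{Ha68} of Grothendieck's splitting theorem
over to the affine flag variety, where it becomes a process of elementary
modifications in the manner of Langton \cite{La75}. In the last section we
return to the curves.

\section{On the construction of sextic algebras from $E_8$-bundles}
\label{construction}

We work over $\CC$. Let $G$ be the simple algebraic group of type $E_8$, and
let $\g$ be its Lie algebra. The group $G$ is both adjoint and simply
connected. We will use the following two facts.

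\begin{enumerate}
\item[(A)] There is a subgroup $\Gamma\cong\Alt_5$ of $G$ whose centralizer $S$
is isomorphic to $\Sym_6$ (see \cite{Bo89,CG93,Fr98}).
\item[(B)] There is exactly one triple of conjugacy classes of elements
$g_2,g_3,g_5\in G$ with $g_n^n=1$ and $\sum_n\dim\g^{g_n}=248$. Their
centralizers have the types $D_8$, $A_8$ and $A_4\times A_4$. The elements of
order $2$, $3$ and $5$ of $\Gamma$ belong to these classes (see
\cite[1.7 and 1.10]{Lu03}).
\end{enumerate}

We fix an element $\gamma\in\Gamma$ of order five. Its centralizer is a group
$Z=(\SL(V)\times\SL(V'))/\mu_5$ with $\dim V=\dim V'=5$, and
\begin{equation}\label{dec}
\g=\mathfrak{sl}(V)\oplus\mathfrak{sl}(V')\oplus
(V\otimes\Lambda^2V')\oplus(V\otimes\Lambda^2V')^*\oplus
(\Lambda^2V\otimes V'^*)\oplus(\Lambda^2V\otimes V'^*)^* .
\end{equation}
The last four summands are the nontrivial eigenspaces of $\gamma$. Since
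$H^2(\Sym_6,\mu_5)=0$, the inclusion $S\subset Z$ lifts to
$\SL(V)\times\SL(V')$. We denote by $V_{\rm st}\subset\CC^6$ the standard
representation of $\Sym_6$.

\begin{lem}\label{group}
We can identify $S$ with $\Sym_6$ in such a way that
$V\cong V_{\rm st}\otimes\mathrm{sgn}$. The centralizer in $G$ of a
transposition is then $(\SL_2\times E_7)/\mu_2$.
\end{lem}

\begin{proof}
For each $s\in S$ the centre of the centralizer of $s$ commutes with $\Gamma$,
and so it is finite. Thus this centralizer is semisimple. If $s$ has order
three, then the centralizer has type $A_8$ or $A_2\times E_6$, and the trace of
$s$ on $\g$ is $-4$ or $5$.

A five-dimensional representation of $\Alt_6$ is either trivial or one of two
irreducible representations, which have the traces $(2,-1)$ and $(-1,2)$ on the
two classes of elements of order three. If such an element has the traces $v$
and $v'$ on $V$ and $V'$, then by \eqref{dec} its trace on $\g$ is
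$$v^2+v'^2-2+v(v'^2-v')+v'(v^2-v).$$
For $(v,v')=(5,5),(5,2),(5,-1),(2,2)$ this equals $248,77,14,14$. Hence the
restrictions of $V$ and $V'$ to $\Alt_6$ are irreducible and not isomorphic.
Each has only one extension to $\Sym_6$ of determinant one. After applying an
outer automorphism if necessary, $V$ is therefore
$V_{\rm st}\otimes\mathrm{sgn}$, and $V'$ is its twist by an outer automorphism.

A transposition has the traces $-3$ and $1$ on $V$ and $V'$, and the traces $2$
and $-2$ on their exterior squares. Its trace on $\g$ is $8+12+4=24$. So its
centralizer has dimension $136$ and type $A_1\times E_7$.
\end{proof}

We fix a transposition $\tau\in S$. It is the element $-1$ of the factor $\SL_2$
of its centralizer. The projection $\Gamma\to\PGL_2$ is nontrivial, because
$\SL_2$ does not centralize $\Gamma$, and hence it is injective. \emph{We let
$\Gamma$ act on $Y:=\proj^1$ through this projection.} We denote by
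$\tilde\Gamma\subset\SL_2$ the binary icosahedral group lying over $\Gamma$, and
we fix a point $y_5\in Y$ with $\gamma y_5=y_5$.

Let $\BB$ be the stack of the $\Gamma$-equivariant $G$-bundles on $Y$ such that
the stabilizer of each point of $Y$ acts on the fibre through a homomorphism
conjugate to its inclusion in $G$. It is the stack of torsors under the
Bruhat--Tits group scheme
$$\GG:=\bigl(\mathrm{Res}_{Y/\bar Y}(G\times Y)\bigr)^\Gamma
\quad\text{over}\quad \bar Y:=Y/\Gamma\cong\proj^1$$
(see \cite{BS15,Da24}). At the three branch points the reductive quotients of the
fibres of $\GG$ are the centralizers listed in (B), so these fibres have no
nontrivial characters. By Heinloth's theorems
\cite[proposition 1, theorems 2 and 3]{He10}, the stack $\BB$ is therefore
smooth and connected, and
$$\mathrm{Pic}(\BB)\cong\mathbb Z .$$
For a bundle $\E$ in $\BB$, the frames of the fibre over $y_5$ in which $\gamma$
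acts as the element $\gamma\in G$ form a $Z$-torsor. By means of $Z\to\PGL(V)$ we
obtain a bundle $\PP\to\BB$ with fibre $\proj(V)$.

For any equivariant bundle $\E$ we abbreviate $H^i(\E):=H^i(Y,\ad\E)^\Gamma$.
If the generators of three stabilizers of orders $2,3,5$ act on the fibres as
$g_2,g_3,g_5$, then the Riemann--Roch theorem on $[Y/\Gamma]$, applied to the
self-dual bundle $\ad\E$, gives
\begin{equation}\label{RR}
\dim H^0(\E)-\dim H^1(\E)=\tfrac12\Bigl(\sum_n\dim\g^{g_n}-248\Bigr).
\end{equation}
On $\BB$ this number is zero. Hence the sheaf $\R:=(R^1\mathrm{pr}_*\ad)^\Gamma$
on $\BB$, whose fibres are the spaces $H^1(\E)$, is locally the cokernel of a
square matrix. Let $D\subset\BB$ be the zero scheme of the determinant.

The trivial bundle $\E_0=Y\times G$, with the diagonal action of $\Gamma$, has
automorphism group $S$ and satisfies $H^1(\E_0)=0$. Every bundle with $H^1=0$ is
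an open point of the irreducible stack $\BB$. Thus $D$ is a divisor and
$$\BB\setminus D=BS .$$
\emph{The divisor $D$ has only one irreducible component.} Indeed, two components
would satisfy a nontrivial relation in $\mathrm{Pic}(\BB)$, and this would yield
a nonconstant function on $BS$. That $D$ is not empty is seen in the next proof.

The stack $BS$ classifies the \'etale algebras of rank six. We define $\A$ to be
the integral closure of $\LO_\BB$ in the universal such algebra. Its formation
commutes with smooth base change, and $\A=\LO\oplus\A_0$, where $\A_0$ is the
kernel of the trace. We are still free to replace the pair $(V,V')$ by
$(V^*,V'^*)$, and this choice will now be made.

\begin{lem}\label{algebra}
The algebra $\A$ is locally free. The divisor $D$ is reduced, it is the
discriminant of $\A$, and the monodromy around it is a transposition. Moreover
$$\proj(\A_0)\cong\PP .$$
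If $\gamma$ acts on the tangent line $T_{y_5}Y$ by $\zeta$, then its eigenspaces
in $\g$ for $\zeta^{\pm1}$ are $V\otimes\Lambda^2V'$ and its dual.
\end{lem}

\begin{proof}
We construct a slice transversal to $D$. Let
$$0\to\LO(-1)\to F_t\to\LO(1)\to0\qquad(t\in\AF^1)$$
be the $\SL_2$-equivariant extension on $Y$ whose class is $t$ times the class
of the Euler sequence. The inclusion $\Gamma\subset(\SL_2\times E_7)/\mu_2$ lifts
to $\tilde\Gamma\to\SL_2\times E_7$. So $F_t$, together with the trivial
$E_7$-bundle, induces a $\Gamma$-equivariant $G$-bundle. For $t=1$ it is $\E_0$,
and we obtain a morphism $\AF^1\to\BB$.

The adjoint bundle is
$\mathfrak{sl}(F_t)\oplus(\mathfrak e_7\otimes\LO)\oplus(\CC^{56}\otimes F_t)$. At
$t=0$ only the summand $\LO(-2)$ of $\mathfrak{sl}(F_0)$ contributes to $H^1$,
and the Kodaira--Spencer class spans this contribution. Hence $\AF^1\to\BB$ is
smooth. The connecting map $H^0(\LO)\to H^1(\LO(-2))$ of the natural filtration
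of $\mathfrak{sl}(F_t)$ is a nonzero multiple of $t$, so $\R$ pulls back to
$\CC[t]/(t)$. Since $D$ is irreducible, it is therefore reduced, and the image of
$\AF^1$ is an open substack $\BB^\circ$ whose complement has codimension at least
two.

We put $t=u^2$. For $u\ne0$ there is a unique isomorphism
$\iota_u\colon F_1\to F_t$ that acts by $u$ on $\LO(-1)$ and by $u^{-1}$ on
$\LO(1)$. It is equivariant, and $\iota_{-u}=\iota_u\circ\tau$. So the monodromy
is $\tau$, and $\A$ pulls back to $\CC[u]\times\CC[t]^4$. Let
$v_1,\dots,v_5$ be a basis of $V_{\rm st}$ such that $\tau v_1=-v_1$ and $\tau$
fixes $v_2,\dots,v_5$. In the trivialization $\iota_u$ a basis of $\A_0$ is
\begin{equation}\label{frame}
u\,v_1,\ v_2,\ \dots,\ v_5 .
\end{equation}

The fibre of $F_t$ over $y_5$ splits into two eigenlines of a lift of $\gamma$.
This trivializes the $Z$-torsor over all of $\AF^1$. In this trivialization
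$\iota_u$ is $\alpha^\vee(u)$, where $\alpha$ is a root of the factor $\SL_2$,
taken with respect to a maximal torus of $(\SL_2\times E_7)/\mu_2$ containing
$\gamma$. We have $\alpha(\gamma)=\zeta^{\pm1}$. So $\alpha$ is a weight of one
of the last four summands of \eqref{dec}. The image of $\alpha^\vee(u)$ in
$\PGL(V)$ is $\diag(u,1,1,1,1)^{\pm1}$ for the first two of them, and
$\diag(u,u,1,1,1)^{\pm1}$ for the other two. Since $\alpha^\vee(-1)=\tau$, we are
in the first case. This proves the last assertion of the lemma.

Passing to $(V^*,V'^*)$ if necessary, we can assume that the exponent is $-1$.
Then $\iota_u^{-1}$ carries a regular projective frame of $\PP$ to the frame
\eqref{frame}. Hence the isomorphism $\proj(\A_0)\cong\PP$, which exists over
$BS$ by Lemma \ref{group}, extends to $\BB^\circ$.

On a smooth chart of $\BB$ over which $\PP$ is trivial, the reflexive sheaf
$\A_0$ is thus a sum of five copies of a line bundle outside a subset of
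codimension two. So it is locally free, and the isomorphism extends everywhere
because $\PGL_5$ is affine. On the slice the discriminant of $\A$ is a nonzero
multiple of $t$, and hence its divisor is $D$.
\end{proof}

To realize arbitrary ramification, we look for a point of $\BB$ at which the
algebra is $\CC[\xi]/(\xi^6)$. We number the simple roots as Bourbaki does, so
that $\alpha_1,\alpha_3,\alpha_4,\dots,\alpha_8$ form a chain and $\alpha_2$ is
joined to $\alpha_4$. Let $\lambda$ be the cocharacter that takes the value $1$ on
$\alpha_4$ and the value $0$ on the other simple roots. It defines a grading
$\g=\bigoplus_{k=-6}^6\g_k$. The derived group of its centralizer $L$ is
$\SL_2\times\SL_3\times\SL_5$, and for $k\ne0$ we have, up to duals,
$$\g_k=\Lambda^k\CC^2\otimes\Lambda^k\CC^3\otimes\Lambda^k\CC^5,$$
where the exponents are read modulo $2$, $3$ and $5$, respectively.

We name the irreducible representations of $\tilde\Gamma$ by their dimensions.
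The symmetric powers of degrees $0,\dots,8$ of the tautological representation
are
$$\rep1,\quad\rep2,\quad\rep3,\quad\rep4_s,\quad\rep5,\quad\rep6,\quad
\rep3'+\rep4,\quad\rep2'+\rep6,\quad\rep4+\rep5 .$$
Those of $\rep2'$ are obtained by interchanging $\rep2,\rep3$ with
$\rep2',\rep3'$. Let $\psi\colon\tilde\Gamma\to L$ be the composition of $\rep2'$
with the principal homomorphism $\SL_2\to L$, so that $\CC^2,\CC^3,\CC^5$ become
$\rep2',\rep3',\rep5$. The cocharacter $h$ of the principal homomorphism
satisfies
$$\langle\alpha_i,h\rangle=2\quad(i\ne4)\qquad\text{and}\qquad
\langle\alpha_4,h\rangle=-(1+2+4)=-7 .$$
Therefore $\psi(-1)=\lambda(-1)$. We induce a $G$-bundle from $\LO(1)$ by means
of $\lambda$, and twist its $\tilde\Gamma$-action by $\psi$. Since $-1$ now acts
trivially, we get a $\Gamma$-equivariant bundle $\E_1$, with
$$\ad\E_1=\bigoplus_k\g_k\otimes\LO(k).$$
The group $\Gm$ acts on $\E_1$ through $\lambda$.

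\begin{lem}\label{special}
The bundle $\E_1$ belongs to $\BB$. The weights of $\Gm$ on $H^0(\E_1)$ are
$0,1,2,3,4$, and those on $H^1(\E_1)$ are $-2,-3,-4,-5,-6$. On the fibre of $\PP$
over $\E_1$ an element $c\in\Gm$ acts as $\diag(1,c,c^2,c^3,c^4)$.
\end{lem}

\begin{proof}
The Clebsch--Gordan formula gives the second column of the following table.
$$
\begin{array}{c|l|c|c}
k&\g_k\cong\g_{-k}&H^0(\LO(k))&H^1(\LO(-k))\\ \hline
0&\rep1+\rep3+3\cdot\rep3'+2\cdot\rep4+3\cdot\rep5&\rep1&0\\
1&\rep2+\rep2'+2\cdot\rep4_s+3\cdot\rep6&\rep2&0\\
2&\rep1+\rep3+\rep3'+2\cdot\rep4+3\cdot\rep5&\rep3&\rep1\\
3&\rep2+\rep2'+\rep4_s+2\cdot\rep6&\rep4_s&\rep2\\
4&\rep3+\rep3'+\rep4+\rep5&\rep5&\rep3\\
5&\rep2'+\rep4_s&\rep6&\rep4_s\\
6&\rep5&\rep3'+\rep4&\rep5
\end{array}
$$
All these representations are self-dual, so the weights can be read off. Both
cohomology groups have dimension five. By \eqref{RR} and (B) the bundle $\E_1$
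has the same local types as $\E_0$, that is, it belongs to $\BB$.

Let $\tilde\gamma\in\tilde\Gamma$ be the lift of $\gamma$ of order five, and let
$\omega$ be its eigenvalue on the fibre of $\LO(1)$ over $y_5$. Then
$\zeta=\omega^{\pm2}$, and the eigenvalues of $\tilde\gamma$ on $\rep2'$ are
$\omega^{2}$ and $\omega^{-2}$. Up to conjugation in $L$, the element $\gamma$
therefore acts on the fibre of $\E_1$ as $g_5=\lambda(\omega)h(\omega^{-2})$. We
find
$$\alpha_4(g_5)=\omega^{15}=1\qquad\text{and}\qquad
\alpha_i(g_5)=\omega^{-4}=\omega\quad(i\neq4).$$
The four roots
$$\alpha_2+\alpha_3+\dots+\alpha_7,\qquad\alpha_4,\qquad
\alpha_1+\alpha_2+\dots+\alpha_6,\qquad\alpha_3+\alpha_4+\dots+\alpha_8$$
are trivial on $g_5$, and in this order they form a chain of type $A_4$. So they
are simple roots of one of the two factors of the centralizer of $g_5$.

The root $\alpha_7+\alpha_8$ takes the value $\zeta^{\pm1}$ on $g_5$. Its
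scalar products with the four roots are $0,0,-1,1$, so it restricts to a weight
of a five-dimensional representation of this factor. By the last assertion of
Lemma \ref{algebra} the factor is $\SL(V)$. Since $\lambda$ takes the value $1$
on each of the four roots, its weights on $V$ are consecutive.
\end{proof}

\begin{thm}\label{universal}
There is a morphism $\Spec\CC[b_2,\dots,b_6]\to\BB$ under which $\A$ pulls back to
$$\CC[b_2,\dots,b_6][\xi]\,/\,(\xi^6+b_2\xi^4+b_3\xi^3+b_4\xi^2+b_5\xi+b_6).$$
\end{thm}

\begin{proof}
We cover $Y$ by two $\Gamma$-stable affine open sets, and represent a basis of
$H^1(\E_1)$ by invariant cocycles $c_k$ with values in
$\g_{-k}\otimes\LO(-k)$, where $k=2,\dots,6$. Regluing $\E_1$ by
$\exp(\sum a_kc_k)$ we obtain a family over $B:=\Spec\CC[a_2,\dots,a_6]$. It is
$\Gm$-equivariant if we attach to $a_k$ the degree $k$. Its Kodaira--Spencer map
is bijective at the origin. Hence $B\to\BB$ is smooth at the origin, and by
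equivariance it is smooth everywhere.

By Lemma \ref{special} the graded module $\R_B$ is presented by a $5\times5$
matrix whose entries have the degrees $j+k$, where $0\le j\le4$ and $2\le k\le6$.
Its determinant has degree $10+20=30$, and by Lemma \ref{algebra} it is the
discriminant of the graded algebra $\A_B$, up to a constant. So the degrees of a
homogeneous basis of $\A_{0,B}$ have the sum $15$. By Lemmas \ref{algebra} and
\ref{special} they are consecutive. Hence they are $1,2,3,4,5$.

In particular the normal algebra $\A_B$ is connected, and so it is a domain. As
$B$ is simply connected, the monodromy group is generated by the monodromies
around the discriminant. Being transitive and generated by transpositions, it is
$\Sym_6$. So there are no intermediate fields, and the basis element $\xi$ of
degree one generates the field of fractions of $\A_B$ over $\CC(B)$. The
determinant of $1,\xi,\dots,\xi^5$ with respect to a homogeneous basis is
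therefore nonzero. It has degree $15-15=0$. Thus $\xi$ generates $\A_B$, and its
characteristic polynomial has the displayed form, with homogeneous polynomials
$b_k\in\CC[a_2,\dots,a_6]$ of degree $k$.

It remains to show that $b_2,\dots,b_6$ are coordinates on $B$, that is, that
$a_k$ occurs in $b_k$ for each $k$. If not, let $j$ be the largest index for which
this fails. Then $a_2,\dots,a_j,b_{j+1},\dots,b_6$ are coordinates, and in these
coordinates the vector field $\partial=\partial/\partial a_j$ annihilates every
$b_k$. So it is tangent to the discriminant $D_B$.

Near a general point of $D_B$ the family is, locally in the smooth topology,
pulled back from the slice used in Lemma \ref{algebra}. There $\R=\LO/(t)$, and
the Kodaira--Spencer map sends a vector field $v$ to a unit times $v(t)$. Hence
the Kodaira--Spencer class of $\partial$ in $\R_B$ vanishes at the generic points
of $D_B$. The module $\R_B$ has projective dimension one, and so it has no
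embedded primes. Thus the class is zero. This contradicts the bijectivity of the
Kodaira--Spencer map at the origin.
\end{proof}

From now on $m$ is a positive integer and $\X:=\proj(1,m)$ is the weighted
projective line, considered as a stack. It is a projective line with one point
$\infty$ whose stabilizer is $\mu_m$. By a \emph{smooth cover} of $\X$ we mean a
finite flat morphism $\pi\colon C\to\X$, \'etale over $\infty$, where $C$ is smooth
but not necessarily connected.

\begin{cor}\label{lift}
For every smooth cover $\pi\colon C\to\X$ of degree six there is a morphism
$\X\to\BB$ under which $\A$ pulls back to the algebra $\pi_*\LO_C$.
\end{cor}

\begin{proof}
Away from the branch points the cover is classified by a morphism to $BS$. The
fibre over a branch point is a subscheme of a smooth curve, so its algebra is
generated by one element. Hence, on a Zariski neighbourhood that contains no
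other branch point, $\pi_*\LO_C$ is generated by an element of trace zero.
Theorem \ref{universal} provides the morphism on this neighbourhood. On the
overlaps all these morphisms take values in $BS$ and classify the same \'etale
algebra, and so they glue.
\end{proof}

\section{The Method}\label{method}

By a \emph{rational family} we mean a family parametrized by a smooth irreducible
rational variety. We will show that the morphisms $\X\to\BB$ fill up countably
many rational families, along each of which the pullback of $\PP$ does not
change.

The line bundles on $\X$ are the bundles $\LO(n)=\LO(n\infty)$, and we call the
integer $n$ the degree. We have $H^0(\LO(n))=0$ for $n<0$, and $H^1(\LO(n))=0$
for $n\ge0$. By Martens and Thaddeus \cite[variations 1 and 2]{MT16}, every
bundle on $\X$ with connected reductive structure group reduces to a maximal
torus, and the automorphism group of a $G$-bundle on $\X$ is a connected linear
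algebraic group.

Let $T\subset G$ be a maximal torus and let $\Lambda$ be its cocharacter lattice,
with the invariant norm for which $|\alpha^\vee|^2=2$. A $T$-bundle on $\X$ is
determined by its degree $\mu\in\Lambda$, where a character $\chi$ gives the line
bundle $\LO(\langle\chi,\mu\rangle)$. We denote the induced $G$-bundle by $E_\mu$.

Let $K=\CC((t))$, let $LG$ be the loop group, let $I\supset T$ be the standard
Iwahori subgroup, and let $\Fl=LG/I$ be the affine flag variety. We fix a
$G$-bundle $E$ on $\X$, and study the sections of
$$E\times^G\Fl\longrightarrow\X .$$
A section $\sigma$ is a reduction of $E\times^GLG$ to an $I$-torsor
$\mathcal I_\sigma$. By means of $I\to T$ it has a \emph{degree} $\mu\in\Lambda$,
which is locally constant in families. We say that $\sigma$ is \emph{split} if
$\mathcal I_\sigma$ reduces to $T$.

We denote by $a_0,\dots,a_8$ the simple affine roots, by $s_i$ the corresponding
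reflections and by $P_i\supset I$ the corresponding minimal parahoric subgroups.
For an affine root $a$ with vector part $\alpha$ we put
$\langle a,\mu\rangle:=\langle\alpha,\mu\rangle$ and $a^\vee:=\alpha^\vee$. The
affine Weyl group acts on the degrees through its finite quotient.

Two sections are \emph{$i$-neighbours} if they have the same image in
$E\times^G(LG/P_i)$. We choose a character $\chi$ with
$\langle\chi,a_i^\vee\rangle=1$. The two-dimensional representation of $P_i$ of
highest weight $\chi$ associates with $\sigma$ a vector bundle $W$ of rank two on
$\X$, and the $i$-neighbours of $\sigma$ correspond bijectively to the line
subbundles of $W$. If $\sigma$ and $\sigma'$ have the degrees $\mu$ and $\mu'$ and
correspond to $N$ and $N'$, then
\begin{equation}\label{degrees}
\langle a_i,\mu\rangle=\deg N-\deg(W/N)\qquad\text{and}\qquad
\mu'=\mu+(\deg N'-\deg N)\,a_i^\vee .
\end{equation}
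When $\langle a_i,\mu\rangle<0$, we call \emph{$i$-step} the passage from $\sigma$
to an $i$-neighbour $\sigma'$ for which $\deg N'$ is maximal.

\begin{lem}\label{step}
After an $i$-step we have $\langle a_i,\mu'\rangle\ge0$. Either $|\mu'|<|\mu|$, or
else $\mu'=s_i\mu$ and the two sections differ at every point of $\X$.
\end{lem}

\begin{proof}
Since $W$ is a sum of two line bundles, we have $\deg N'\ge\frac12\deg W$, which is
the first assertion. We put $n:=-\langle a_i,\mu\rangle>0$ and
$k:=\deg N'-\deg N$. Then $k\geq n/2>0$, so the map $N'\to W/N$ is not zero. Hence
$k\le n$, with equality if and only if $W=N\oplus N'$. By \eqref{degrees} we have
$|\mu'|^2=|\mu|^2-2k(n-k)$, and $\mu'=s_i\mu$ if $k=n$.
\end{proof}

For a flag variety of finite dimension such steps come to an end, when the degree
has become dominant. Here a further step is possible whenever $\mu\ne0$. The
point is that a well chosen sequence of steps along which the norm never drops
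forces the section to be split.

\begin{redlem}\label{reduction}
Every section can be transformed into a split section by finitely many steps.
\end{redlem}

\begin{proof}
We proceed by induction on $|\mu|^2$. Let $p$ be a general point of the
fundamental alcove. The ray $p+\mathbb R_{\ge0}\,\mu$ crosses one wall at a time.
It defines a sequence of reduced words $w_n=s_{i_1}\cdots s_{i_n}$ such that the
roots
$$\beta_n:=w_{n-1}(a_{i_n})\qquad(n=1,2,\dots)$$
run through all positive affine roots $\beta$ with $\langle\beta,\mu\rangle<0$.
If $\mu=0$, the sequence is empty.

We start with $\sigma_0:=\sigma$. If $\sigma_{n-1}$ has the degree
$w_{n-1}^{-1}\mu$, then
$\langle a_{i_n},w_{n-1}^{-1}\mu\rangle=\langle\beta_n,\mu\rangle<0$, and we define
$\sigma_n$ by an $i_n$-step. If the norm drops, we apply the induction hypothesis.
Otherwise, by Lemma \ref{step}, the section $\sigma_n$ has the degree
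$w_n^{-1}\mu$ and differs everywhere from $\sigma_{n-1}$. We assume that this
happens for every $n$, and we will show that $\sigma$ itself is split.

Since the word $w_n$ is reduced, the sections $\sigma$ and $\sigma_n$ have the
relative position $w_n$ at every point of $\X$. Thus $\sigma_n$ is a section of the
bundle of Schubert cells $\mathcal I_\sigma\times^I(Iw_nI/I)$, that is, a reduction
of $\mathcal I_\sigma$ to
$$I_n:=I\cap w_nIw_n^{-1}.$$
These reductions are compatible with each other, because a minimal gallery of a
given type is determined by its ends. The group $I_n$ is obtained from $I$ by
omitting the root subgroups of $\beta_1,\dots,\beta_n$. Modulo any congruence
subgroup of $I$ it agrees, for large $n$, with $I_\infty:=\bigcap_nI_n$. Hence
$\mathcal I_\sigma$ reduces to $I_\infty$. If $\mu=0$, this holds with $I_\infty=I$.

The group $I_\infty$ is the semidirect product of $T$ and a pro-unipotent group.
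The latter is filtered by normal subgroups whose successive quotients are
additive groups, on each of which $T$ acts trivially or by a root $\alpha$ with
$\langle\alpha,\mu\rangle\ge0$. The obstructions to lifting a reduction to $T$
through this filtration lie in the groups $H^1(\X,\LO)$ and
$H^1(\X,\LO(\langle\alpha,\mu\rangle))$. They all vanish, and so $\sigma$ is split.
\end{proof}

\begin{lem}\label{split}
Every split section belongs to one of countably many rational families of sections.
\end{lem}

\begin{proof}
Let $\sigma$ be split of degree $\mu$. A reduction to $T$ gives an isomorphism
$E_\mu\times^GLG\to E\times^GLG$ which carries the standard section to $\sigma$.
Such an isomorphism is a $K$-point of the scheme $\Isom(E_\mu,E)$. Indeed, in a
faithful representation it is given by an element of
$H^0(\X,\mathcal F((t)))=H^0(\X,\mathcal F)\otimes K$ for a suitable vector bundle
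$\mathcal F$.

This scheme of finite type is therefore not empty, and we fix a $\CC$-point of it.
It determines a split section $\sigma_\mu$, and
$$\sigma=f\cdot\sigma_\mu\qquad\text{for some }f\in A(K),\quad\text{where }
A:=\Aut(E).$$
The stabilizer of $\sigma_\mu$ contains the kernel of $A(\CC[[t]])\to A(\CC)$, so
it is open in the $t$-adic topology.

By the decompositions of Levi and Bruhat, $A$ is a finite union of locally closed
subsets of the form $\Gm^r\times\AF^s$. The element $f$ is a $K$-point of one of
them. We can truncate its coordinates to Laurent polynomials without changing
$\sigma$. Let us bound the exponents that occur, and fix the orders of the first
$r$ coordinates. Then the coefficients vary in a product of copies of $\Gm$ and
$\AF^1$, which maps to the loop group of $A$ and so parametrizes a family of
sections. There are only countably many choices of these data and of $\mu$.
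\end{proof}

We now run the steps backwards. This imposes no condition on the parameters
already chosen.

\begin{thm}\label{local}
Every section of $E\times^G\Fl$ belongs to one of countably many rational
families of sections.
\end{thm}

\begin{proof}
We consider a rational family of sections over a variety $Q$, whose degree $\mu'$
satisfies $\langle a_i,\mu'\rangle\ge0$. It has an associated bundle $W$ of rank two
on $\X\times Q$. By \eqref{degrees} each $W_q$ is an extension of $\LO(e)$ by
$\LO(d)$, with constant integers $d\ge e$. Hence $W_q\cong\LO(d)\oplus\LO(e)$ for
every $q\in Q$.

For each integer $n$ the spaces $\mathrm{Hom}(\LO(n),W_q)$ therefore form a vector
bundle over $Q$. The nowhere vanishing homomorphisms form an open subset of its
total space. If it is not empty, it is a rational variety, and it parametrizes all
$i$-neighbours of the members of the family that have the corresponding degree.

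We start with the families of Lemma \ref{split}, and apply this construction
finitely many times in all possible ways. By the Reduction Lemma and the first
assertion of Lemma \ref{step} we reach every section.
\end{proof}

\begin{thm}\label{global}
There are countably many rational families of morphisms $\X\to\BB$ such that every
morphism is isomorphic to a member of one of them, and such that along each family
the pullback of $\PP$ to $\X$ has constant isomorphism type.
\end{thm}

\begin{proof}
We use Steinberg's theorem \cite[1.9]{St65}, by which the torsors under a
connected linear algebraic group over the field $\CC(\bar Y)$ are trivial. Since
$G=\Aut(G)$, it allows us to identify $\GG$ with the constant group scheme outside
a finite set $\Sigma\subset\bar Y$. We include in $\Sigma$ the three branch points
and the pole of a coordinate $y$ of $\bar Y$. At each point of $\Sigma$ the group
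scheme $\GG$ corresponds to a parahoric subgroup of $LG$, which is conjugate to one
containing $I$.

A morphism $\X\to\BB$ is a $\GG$-torsor $\E$ on $\X\times\bar Y$. There are only
countably many $G$-bundles on $\X$, so one of them, say $E$, occurs over infinitely
many points of $\bar Y\setminus\Sigma$. The scheme $\Isom(E,\E)$ is of finite type
over $\bar Y\setminus\Sigma$, and hence its generic fibre is not empty. This fibre
is a torsor under the connected group $\Aut(E)$, so it has a rational point. Thus
$\E$ is isomorphic to the pullback of $E$ outside the fibres over $\Sigma$ and over
finitely many further points $z_1,\dots,z_n$.

By formal gluing (see \cite[proposition 4]{He10}), the extensions of this pullback
across one of the omitted fibres correspond to the sections of
$E\times^G(LG/P)$. Here $P\supset I$ is the standard parahoric subgroup of the
appropriate type, and the correspondence holds in families. Each of these sections
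lifts to $E\times^G\Fl$. Indeed, a lift is a reduction to a Borel subgroup of a
bundle on $\X$ whose structure group is the reductive quotient of $P$.

By Theorem \ref{local} each lift belongs to one of countably many rational
families. We take the product of these families over the omitted fibres. We also
let $z_1,\dots,z_n$ vary as distinct points of $\bar Y\setminus\Sigma$, using
$y-z_j$ as the local parameter at $z_j$. By gluing we obtain a rational family of
$\GG$-torsors that contains $\E$. Only countably many families arise in this way.

It remains to choose the lift suitably at the image of $y_5$. There the reductive
quotient is $Z$, and the $Z$-bundle on $\X$ is the one that defines the pullback of
$\PP$. Since this bundle reduces to a maximal torus, it has a Borel reduction whose
degree is nonnegative on all positive roots of $Z$. We choose this lift. Then for
every member of the resulting family the $Z$-bundle has a Borel reduction of the
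same degree. As line bundles of nonnegative degree have no $H^1$, it is induced from
the torus bundle of that degree. So its isomorphism type is constant. We keep only
the families obtained by such choices.
\end{proof}

\section{Working with semigroups of multiplicity at most six}

We first combine the two preceding sections.

\begin{thm}\label{covers}
There are countably many rational families of smooth covers $\pi\colon C\to\X$ of
degree six such that every smooth cover of degree six occurs in one of them, and
such that along each family the vector bundle $\pi_*\LO_C$ has constant isomorphism
type.
\end{thm}

\begin{proof}
We pull $\A$ back to the families of Theorem \ref{global}. By Lemma \ref{algebra}
we obtain families of finite flat covers of degree six along which
$\proj(\A_0)$ has constant isomorphism type. The degree of $\A_0$ is constant as
well. Hence so is the isomorphism type of $\A_0$, and that of $\LO\oplus\A_0$.

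We restrict each family to the open subset where the cover is smooth and \'etale
over $\infty$, and discard the families for which this subset is empty. By Corollary
\ref{lift} every smooth cover still occurs.
\end{proof}

Let $\N$ be a numerical semigroup of multiplicity $m\ge2$. For $i=0,\dots,m-1$ let
$w_i$ be the smallest element of $\N$ that is congruent to $i$ modulo $m$. Let
$(C,P)$ be a smooth pointed curve with Weierstrass semigroup $\N$, and let $x$ be a
function with pole divisor $mP$. The sections $1$ of $\LO_C(P)$ and $x$ of
$\LO_C(mP)$ define a smooth cover
$$\pi\colon C\longrightarrow\X=\proj(1,m)$$
of degree $m$, such that $\pi^{-1}(\infty)=P$ and $\pi^*\LO(1)=\LO_C(P)$. Functions
with the pole orders $w_0,\dots,w_{m-1}$ form a basis of $\bigoplus_nH^0(C,nP)$ over
the graded polynomial ring generated by these two sections. Therefore
\begin{equation}\label{apery}
\pi_*\LO_C\cong\LO(-w_0)\oplus\dots\oplus\LO(-w_{m-1}).
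\end{equation}
Conversely, let a smooth cover satisfy \eqref{apery}, and let the preimage of
$\infty$ be a single point $P$ with trivial stabilizer. Then
$h^0(C,nP)=\sum_ih^0(\X,\LO(n-w_i))$ for every $n$, and so the Weierstrass semigroup
at $P$ is $\N$.

\begin{thm}\label{main}
Let $\N$ be a numerical semigroup of positive genus and of multiplicity at most six.
Then $\M$ is the union of the images of finitely many morphisms from rational
varieties. In particular, every irreducible component of $\M$ is unirational.
\end{thm}

\begin{proof}
Let $(C,P)$ be a point of $\M$. We add $6-m$ disjoint copies of $\X$ to the cover
$C\to\X$. By Theorem \ref{covers} the resulting cover of degree six is a member of
a family over a rational variety $Q$, taken from a fixed countable list.

The family is smooth and proper over the connected base $Q$. So the connected
components of every member have the degrees $m,1,\dots,1$. Those of degree one are
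copies of $\X$. Those of degree $m$ form a family of smooth covers $C_q\to\X$, and
they all satisfy \eqref{apery}, because the direct image of the structure sheaf does
not change along $Q$.

The preimage of $\infty$ in $C_q$ is an \'etale cover of $B\mu_m$, whose type does
not depend on $q$. So it is a single point $P_q$ with trivial stabilizer. Thus
$(C_q,P_q)$ is a family of smooth pointed curves with Weierstrass semigroup $\N$. It
defines a morphism $Q\to\M$ whose image contains $(C,P)$.

We have covered $\M$ by countably many such images. They are constructible and $\CC$
is uncountable, so by noetherian induction finitely many of them suffice. Each
irreducible component of $\M$ is then the closure of one of these images.
\end{proof}

For the semigroups of Contiero and St\"ohr the bundle \eqref{apery} is
$$\LO\oplus\bigoplus_{j=2}^{5}\LO(-j-6\tau)\oplus\LO(-7-12\tau),$$
which is far from balanced. A parametrization of the general sextic cover would not
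reach such loci. They are reached here because Theorem \ref{global} holds the
splitting type fixed.

Finally we take $m=1$. Every sextic cover of $\proj^1$ becomes \'etale over $\infty$
after a change of coordinates, and simple branching is an open condition. Theorem
\ref{covers} and the last paragraph of the preceding proof therefore give the same
conclusion for all Maroni strata.

\begin{cor}
Let $\mathcal W$ be a vector bundle of rank six on $\proj^1$. In the Hurwitz space of
the simply branched connected covers $\pi\colon C\to\proj^1$ of degree six, taken up to
automorphisms of $\proj^1$, every irreducible component of the locus where
$\pi_*\LO_C\cong\mathcal W$ is unirational.
\end{cor}

\begin{thebibliography}{CFV18}

\bibitem[BS15]{BS15} V. Balaji and C. S. Seshadri, \emph{Moduli of parahoric
$\mathcal G$-torsors on a compact Riemann surface}, J. Algebraic Geom. \textbf{24} (2015).

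\bibitem[Bo89]{Bo89} A. V. Borovik, \emph{The structure of finite subgroups of simple
algebraic groups}, Algebra i Logika \textbf{28} (1989).

\bibitem[Bu11]{Bu11} E. M. Bullock, \emph{Irreducibility and stable rationality of the loci
of Weierstrass points on curves of genus at most six}, arXiv:1105.2784.

\bibitem[Ca96]{Ca96} G. Casnati, \emph{Covers of algebraic varieties II}, J. Algebraic Geom.
\textbf{5} (1996).

\bibitem[CE96]{CE96} G. Casnati and T. Ekedahl, \emph{Covers of algebraic varieties I},
J. Algebraic Geom. \textbf{5} (1996).

\bibitem[CG93]{CG93} A. M. Cohen and R. L. Griess, Jr., \emph{Non-local Lie primitive
subgroups of Lie groups}, Canad. J. Math. \textbf{45} (1993).

\bibitem[CFV18]{CFV18} A. Contiero, A. L. Fontes and J. Q. Vargas, \emph{On the dimension of
the stratum of the moduli of pointed curves by Weierstrass gaps}, arXiv:1811.12894.

\bibitem[CS13]{CS13} A. Contiero and K.-O. St\"ohr, \emph{Upper bounds for the dimension of
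moduli spaces of curves with symmetric Weierstrass semigroups}, J. London Math. Soc.
\textbf{88} (2013).

\bibitem[Da24]{Da24} C. Damiolini, \emph{On equivariant bundles and their moduli spaces},
C. R. Math. Acad. Sci. Paris \textbf{362} (2024).

\bibitem[De73]{De73} P. Deligne, \emph{Intersections sur les surfaces r\'eguli\`eres}, SGA 7,
Expos\'e X, Lecture Notes in Math. 340, Springer, 1973.

\bibitem[EH87]{EH87} D. Eisenbud and J. Harris, \emph{Existence, decomposition, and limits of
certain Weierstrass points}, Invent. Math. \textbf{87} (1987).

\bibitem[FV26]{FV26} S. Frengley and S. Vemulapalli, \emph{Tschirnhausen bundles of sextic
covers of $\proj^1$}, arXiv:2604.04709.

\bibitem[Fr98]{Fr98} D. D. Frey, \emph{Conjugacy of $\Alt_5$ and $\SL(2,5)$ subgroups of
$E_8(\CC)$}, Mem. Amer. Math. Soc. \textbf{133} (1998).

\bibitem[FM00]{FM00} R. Friedman and J. W. Morgan, \emph{Holomorphic principal bundles over
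elliptic curves II: the parabolic construction}, J. Differential Geom. \textbf{56} (2000).

\bibitem[Ge12]{Ge12} F. Gei\ss, \emph{The unirationality of Hurwitz spaces of 6-gonal curves
of small genus}, Doc. Math. \textbf{17} (2012).

\bibitem[Ha68]{Ha68} G. Harder, \emph{Halbeinfache Gruppenschemata \"uber vollst\"andigen
Kurven}, Invent. Math. \textbf{6} (1968).

\bibitem[HM82]{HM82} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli
space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem[He10]{He10} J. Heinloth, \emph{Uniformization of $\mathcal G$-bundles}, Math. Ann.
\textbf{347} (2010), arXiv:0711.4450.

\bibitem[La75]{La75} S. G. Langton, \emph{Valuative criteria for families of vector bundles on
algebraic varieties}, Ann. of Math. \textbf{101} (1975).

\bibitem[Lu03]{Lu03} G. Lusztig, \emph{Homomorphisms of the alternating group $\mathcal A_5$
into reductive groups}, J. Algebra \textbf{260} (2003), arXiv:math/0202111.

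\bibitem[MT16]{MT16} J. Martens and M. Thaddeus, \emph{Variations on a theme of Grothendieck},
Compos. Math. \textbf{152} (2016), arXiv:1210.8161.

\bibitem[Pf18]{Pf18} N. Pflueger, \emph{On nonprimitive Weierstrass points}, Algebra Number
Theory \textbf{12} (2018), arXiv:1608.05666.

\bibitem[Pi74]{Pi74} H. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action},
Ast\'erisque \textbf{20} (1974).

\bibitem[St65]{St65} R. Steinberg, \emph{Regular elements of semisimple algebraic groups},
Publ. Math. IH\'ES \textbf{25} (1965).

\bibitem[St22]{St22} J. Stevens, \emph{The dimension of the moduli space of pointed algebraic
curves of low genus}, arXiv:2202.09687.

\bibitem[WY92]{WY92} D. J. Wright and A. Yukie, \emph{Prehomogeneous vector spaces and field
extensions}, Invent. Math. \textbf{110} (1992).

\end{thebibliography}

\end{document}
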